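\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathscr K}
\newcommand{\X}{\mathscr X}
\newcommand{\h}{\hslash}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Large data scattering for Vlasov--Yukawa and Fermi gases]{Large data scattering for the Vlasov--Yukawa system and the semiclassical limit of Fermi gases for all times}
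\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a three-dimensional Fermi gas in the mean-field semiclassical regime, together with its classical limit, the Vlasov equation. The pair potential is repulsive, of short range and of arbitrary strength; the Yukawa potential is included. We prove that for every bounded, compactly supported datum the spatial density of the Vlasov solution decays at the optimal rate $|t|^{-3}$, that the solution scatters, and that the wave operators are bijective. No smallness, symmetry or smoothness of the datum is required. We then show that the $N$-body Schr\"odinger dynamics converges to the Vlasov dynamics uniformly on the whole time axis, so that quantum scattering is described in the limit by the nonlinear scattering operator. For Fermi seas the convergence holds in trace norm.
\end{abstract}

\maketitle

\section{Introduction}

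A cloud of mutually repelling fermions released in empty space expands, becomes dilute, and is expected to end up moving freely. Such a cloud has two standard descriptions. The microscopic one is the Schr\"odinger equation with Hamiltonian
\begin{equation}\label{eq:H}
H_N=H_N^0+\frac1N\sum_{j<k}V(x_j-x_k),\qquad H_N^0=-\frac{\h^2}{2}\sum_{j=1}^N\Delta_{x_j},\qquad (2\pi\h)^3N=1 .
\end{equation}
The macroscopic one is the Vlasov equation on $\R^3\times\R^3$,
\begin{equation}\label{eq:V}
\partial_tf+v\cdot\nabla_xf+F_f\cdot\nabla_vf=0,\qquad F_f=-\nabla V*\rho_f,\qquad \rho_f=\int f\dd v .
\end{equation}
For $V(x)=c\,e^{-|x|}/|x|$ this is the Vlasov--Yukawa, or screened Vlasov--Poisson, system. A scattering experiment records the state of the gas at $t=+\infty$, with $N$ fixed. Two questions therefore arise. Do large solutions of \eqref{eq:V} scatter? If they do, does the limit $N\to\infty$ commute with $t\to\infty$?

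The first question has been answered near vacuum. After the work of Bardos and Degond \cite{BD} on the Coulomb case, decay and scattering of small solutions of the screened system were studied in \cite{CHL,Du,IRW}. For large data most of the literature concerns the Coulomb force. There one has global existence \cite{Pf,LPe}, non-optimal decay \cite{IR,Pe}, and precise asymptotics when sufficient decay of the field is assumed \cite{Pa}. We know of no earlier proof of optimal decay or asymptotic completeness for general large solutions of the screened system.

Concerning the second question, the passage from \eqref{eq:H} to the Hartree and Vlasov equations on bounded time intervals goes back to \cite{NS,Sp}; see also \cite{LPa,BPS,CLS}. For infinite times, the closest results we know are those of Hadama and Hong \cite{HH} and of the recent preprint \cite{Str}. They relate Hartree and Vlasov scattering states for small data, and do not treat the $N$-body problem. For bosons at fixed $\h$, see \cite{GV1,DL,NRS}.

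We answer both questions for repulsive potentials which are at most Coulomb singular and decay like $|x|^{-2-\delta}$ (Assumption \ref{hyp:V}). Our first result, Theorem \ref{thm:cl}, states that for every bounded, compactly supported $f(0)\ge0$,
\begin{equation}\label{eq:i1}
\|\rho_{f(t)}\|_{\infty}\le C\jb t^{-3},\qquad f(t,x+tv,v)\xrightarrow[t\to\pm\infty]{L^1}\Lambda^\pm f(0),
\end{equation}
where $\jb t=(1+t^2)^{1/2}$, and that the wave operators $\Lambda^\pm$ are bijective. Our second result, Theorem \ref{thm:q}, concerns the observable $O_N(\varphi;t)$ which measures the average of $\varphi(x-tv,v)$ over the particles at time $t$. If the states $\Gamma_N$ have energy $O(N)$ and classical limit $f(0)$, then
\begin{equation}\label{eq:i2}
\lim_{N\to\infty}\ \sup_{t\in\R}\ \Tr\Gamma_N\Big(O_N(\varphi;t)-\int\varphi(x-tv,v)f(t,x,v)\dd x\dd v\Big)^2=0 .
\end{equation}
The classical limit may also be prescribed at $t=-\infty$. The outgoing gas is then described by the scattering operator $\Lambda^+\circ(\Lambda^-)^{-1}$ (Corollary \ref{cor:S}). If $f(0)$ is an indicator function, the Vlasov and Hartree approximations hold in trace norm, uniformly in time (Section \ref{sec:sea}).

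The guiding idea is due to Ammari, Falconi and Olivieri \cite{AFO}, who used it for the meson field of a confined particle-field model. In Cook's method one places all the time decay on the freely evolving test function, and one asks of the state only a bound which is uniform in time and in $\h$. The Cook integral then converges uniformly in $\h$, and Wigner measures can be propagated up to $t=\pm\infty$. At fixed $\h$, a related device underlies the free channel wave operators of \cite{SW}. In our setting there is no confinement, and the bound on the state is the Pauli principle.

The same estimate applies to the Vlasov equation. Together with the pseudo-conformal identity \cite{GV2,IR,Pe}, it shows that almost every characteristic is asymptotically free. To obtain a bound which is uniform over all characteristics, we apply Serre's compensated integrability \cite{Se1,Se2,Se3} to the particles that receive a large total impulse, and iterate over the size of this impulse.

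\medskip
\noindent\emph{Plan of the article.} Section \ref{sec:model} introduces the model, and Section \ref{sec:est} contains the technical estimates. The classical scattering theory is developed in Section \ref{sec:cl} and the semiclassical limit in Section \ref{sec:q}. Fermi seas are treated in Section \ref{sec:sea}. Section \ref{sec:open} lists some open problems.

\section{Fermi gas, Wigner measures and asymptotic observables}\label{sec:model}

\subsection{The Hamiltonian}
The following assumption is in force throughout.

\begin{hyp}\label{hyp:V}
The potential $V\in C^2(\R^3\setminus\{0\})$ is real and even, and for some $\delta\in(0,2/5]$,
\begin{gather}
|\partial^\alpha V(x)|\le C|x|^{-1-|\alpha|}\jb x^{-1-\delta}\qquad(|\alpha|\le2),\tag{A1}\label{A1}\\
x\cdot\nabla V(x)\le0 .\tag{A2}\label{A2}
\end{gather}
\end{hyp}

It covers $c\,e^{-m|x|}/|x|$ for all $c,m>0$. It implies $V\ge0$, $V\in L^2$, $\nabla V\in L^1$, and
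\begin{equation}\label{eq:Vb}
V(x)\le C|x|^{-2-\delta},\qquad |\nabla V(x)|\le C|x|^{-\beta}\quad(2\le\beta\le3).
\end{equation}
The operator $H_N$ acts on the antisymmetric subspace of $L^2(\R^{3N})$ and is self-adjoint on the domain of $H^0_N$. A state is a nonnegative operator $\Gamma_N$ of trace one on this subspace, and $\Gamma_N(t)=e^{-itH_N/\h}\Gamma_Ne^{itH_N/\h}$.

We write $\|\cdot\|$, $\|\cdot\|_{\rm tr}$ and $\|\cdot\|_{\rm HS}$ for the operator, trace and Hilbert--Schmidt norms. Since fermionic occupation numbers are at most one, every self-adjoint one-particle operator $A$ of trace class satisfies, on antisymmetric functions,
\begin{equation}\label{eq:pauli}
\Big\|\sum_jA_j\Big\|\le\|A\|_{\rm tr}.
\end{equation}

\subsection{Semiclassical limit and Wigner measures}
All symbols are real unless they arise from a product of operators. Let $\Op$ be the Weyl quantization, with $v$ quantized as $p=-i\h\nabla$. Let $|z\rangle$ be the Gaussian coherent state centered at $z=(x,v)$, and put
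\[
T(\varphi)=(2\pi\h)^{-3}\int\varphi(z)\,|z\rangle\langle z|\dd z ,
\]
and similarly for several particles. For symbols in $C_b^\infty$ we use three standard facts \cite{Zw}: $\|\Op(\Phi)\|=O(1)$, $\|\Op(\Phi)-T(\Phi)\|=O(\h)$, and $i/\h$ times a commutator equals the quantized Poisson bracket up to $O(\h)$ in norm. For $\Phi\in C_b^\infty(\R^{6k})$ set
\[
O_N(\Phi)=N^{-k}\sum_{j_1,\dots,j_k\ \rm distinct}\Op(\Phi)_{j_1\dots j_k}.
\]

The Husimi function of a state $\Gamma_N$ is a probability density on $\R^{6N}$. Let $(z_1,\dots,z_N)$ have this law, and let $\pi_N=N^{-1}\sum_j\delta_{z_j}$. For $\Phi_l\in C_b^\infty(\R^{6k_l})$ we have, uniformly in the state,
\begin{equation}\label{eq:mom}
\Tr\Gamma_N\,O_N(\Phi_1)\cdots O_N(\Phi_n)=\E\prod_{l=1}^n\jb{\pi_N^{\otimes k_l},\Phi_l}+O(\h).
\end{equation}
Indeed, terms with a repeated index contribute $O(1/N)$ to each side, and the remaining terms agree once $\Op$ is replaced by $T$.

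The positive measures on $\R^6$ of mass at most one form a compact metrizable space for the vague topology. A \emph{Wigner measure} of $(\Gamma_N)$ is a limit point $\mu$ of the laws of $\pi_N$ on this space; compare \cite{FLS}. Define
\[
\K=\Big\{f:\ 0\le f\le1,\ \int f\le1\Big\},\qquad
\X=\Big\{f\in\K:\ \int f=1,\ \operatorname{supp}f\text{ compact}\Big\}.
\]
The set $\K$ is vaguely compact, and every Wigner measure is concentrated on it. To see this, take $0\le\varphi\in C_c^\infty$. Since $\Tr T(\varphi)=N\int\varphi$, \eqref{eq:pauli} gives $\|O_N(\varphi)\|\le\int\varphi+O(\h)$. By \eqref{eq:mom}, $\int\jb{f,\varphi}^n\dd\mu(f)\le(\int\varphi)^n$ for every $n$. Hence $\jb{f,\varphi}\le\int\varphi$ for $\mu$-almost every $f$, and it suffices to use countably many $\varphi$.

\begin{remark}
The normalizations in $\X$ impose no smallness. The substitution $f(t,x,v)=a\tilde f(bt,x,v/b)$ replaces $V$ by $abV$ in \eqref{eq:V}. For suitable $a,b>0$ it brings any nonzero, bounded, compactly supported datum $f(0)\geq0$ into $\X$.
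\end{remark}

\subsection{Asymptotic observables}
For a function $\varphi$ on $\R^6$ let $\varphi_t(x,v)=\varphi(x-tv,v)$. Since $H_N^0$ is quadratic, $e^{-itH_N^0/\h}O_N(\varphi)e^{itH^0_N/\h}=O_N(\varphi_t)$.

\begin{definition}
For $\varphi\in C_c^\infty(\R^6)$ and $t\in\R$ we set
\[
O_N(\varphi;t)=e^{itH_N/\h}\,O_N(\varphi_t)\,e^{-itH_N/\h}.
\]
The asymptotic observables are $O_N(\varphi;\pm\infty)=\lim_{t\to\pm\infty}O_N(\varphi;t)$.
\end{definition}

These operators are bounded uniformly in $N$ and $t$. The limits exist in norm by Proposition \ref{prop:cook}.

\section{Technical estimates}\label{sec:est}

\subsection{Energy and force estimates}
Let $\vartheta(r)=r\log(e/r)$ for $r\le1$ and $\vartheta(r)=1$ for $r\ge1$. This function is concave and nondecreasing, and $\int_0^1\dd r/\vartheta(r)=\infty$.

\begin{lemma}\label{lem:en}
Let $f\in\K$, let $u:\R^3\to\R^3$ be measurable, and let $2\le\gamma\le12/5$. Then
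\begin{equation}\label{eq:hls}
\iint\frac{\rho_f(x)\rho_f(x')}{|x-x'|^\gamma}\dd x\dd x'\le C\Big(\int|v-u(x)|^2f\Big)^{\gamma/2}.
\end{equation}
Moreover, for $a\in\R^3$,
\begin{equation}\label{eq:ll}
\|\nabla V(\cdot-a)-\nabla V\|_1\le C\vartheta(|a|).
\end{equation}
\end{lemma}

\begin{proof}
For every $R>0$ we have $\rho_f\le CR^3+R^{-2}\int|v-u|^2f\dd v$. Optimizing in $R$ gives $\int\rho_f^{5/3}\le C\int|v-u|^2f$. By the Hardy--Littlewood--Sobolev inequality and interpolation with $\|\rho_f\|_1\le1$, the left side of \eqref{eq:hls} is at most $C\|\rho_f\|^2_{6/(6-\gamma)}\le C(\int\rho_f^{5/3})^{\gamma/2}$.

In \eqref{eq:ll} we may assume $|a|\le1$. The region $|x|\le2|a|$ contributes $C|a|$. On its complement, \eqref{A1} bounds the integrand by $C|a||x|^{-3}\jb x^{-1}$.
\end{proof}

\subsection{Dispersive estimates}
For $\nabla W\in L^1$, $f\in\K$ and $\psi\in C^1_c(\R^6)$, set
\[
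b_W(f,\psi)=-\int f\,(\nabla W*\rho_f)\cdot\nabla_v\psi\dd x\dd v .
\]

\begin{lemma}\label{lem:disp}
Let $f\in\K$, $t\in\R$ and $\lambda>0$.
\begin{enumerate}
\item[i)] If $f$ vanishes where $|(x-tv,v)|>\lambda$, then for $2\le\beta\le3$,
\[
\|\rho_f\|_\infty\le C\lambda^3\jb t^{-3},\qquad
\|F_f\|_\infty\le C_\beta\,\lambda^\beta\jb t^{-\beta}\|f\|_1^{1-\beta/3}.
\]
\item[ii)] If $\varphi\in C^1_c$ is supported in $\{|z|\le\lambda\}$, then
\[
|b_W(f,\varphi_t)|\le C\lambda^3\|\nabla\varphi\|_\infty\|\nabla W\|_1\jb t^{-2}.
\]
\item[iii)] For $\psi\in C_c^1$ and $E<\infty$, $b_V(\cdot,\psi)$ is continuous on $\{f\in\K:\int|v|^2f\le E\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $x$, the set $\{v:|(x-tv,v)|\le\lambda\}$ lies in a ball of radius $\lambda/\jb t$. This bounds $\rho_f$. It also gives ii), because $|\nabla_v\varphi_t|\le\jb t\|\nabla\varphi\|_\infty$ and $\|\nabla W*\rho_f\|_1\le\|\nabla W\|_1$.

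For $\beta=3$ the bound on $F_f$ follows from $\nabla V\in L^1$. For $\beta<3$ use \eqref{eq:Vb} and $\||x|^{-\beta}*\rho\|_\infty\le C_\beta\|\rho\|_\infty^{\beta/3}\|\rho\|_1^{1-\beta/3}$.

By ii), it suffices to prove iii) with $V$ replaced by $W\in C_c^\infty$. Then $b_W$ is the integral of $f\otimes f$ against a continuous function compactly supported in $(x,v,x')$. A cutoff at $|v'|\sim R$ produces an error $O(E/R^2)$.
\end{proof}

Here is the quantum counterpart of ii). For real $W\in L^2(\R^3)$ and $\varphi\in C_c^\infty(\R^6)$, define the seminorm
\[
[W]_\varphi=\sup_{N,\,t\in\R,\,y\in\R^3}\ \frac{\jb t^{3/2}}{N\h}\,\big\|[W(\cdot-y),\Op(\varphi_t)]\big\|_{\rm tr}.
\]

\begin{lemma}\label{lem:comm}
We have $[V]_\varphi<\infty$. There are $W_n\in C_c^\infty(\R^3)$ such that $\|\nabla(V-W_n)\|_1\to0$ and $[V-W_n]_\varphi\to0$ for every $\varphi$.
\end{lemma}

\begin{proof}
Put $\ell=\h\jb t$. We first factor $\Op(\varphi_t)=B_1B_2$ so that the kernels satisfy
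\begin{equation}\label{eq:ker}
|B_k(x,x')|\le\ell^{-3}\kappa\big((x-x')/\ell\big),\qquad \kappa(\xi)=C_\varphi|\xi|^{-1}\jb\xi^{-5}.
\end{equation}
Take $B_2=(1+|p|^2)^{-1}$ if $|t|\le1$, and $B_2=(1+|x-tp|^2)^{-1}$ otherwise. Note that $x-tp=e^{i|x|^2/2t\h}(-tp)e^{-i|x|^2/2t\h}$. In both cases the kernel of $B_2$ therefore has modulus $e^{-|x-x'|/\ell'}/(4\pi\ell'^2|x-x'|)$ with $\ell/\sqrt2\le\ell'\le\ell$.

Since $B_2^{-1}$ has a polynomial symbol, $B_1=\Op(\varphi_t)B_2^{-1}$ equals $\Op(\psi_t)$, where $\psi$ stays in a bounded subset of $C_c^\infty$. Its kernel is
\[
(2\pi\h)^{-3}\int\psi\Big(\frac{x+x'}2-tv,v\Big)e^{iv\cdot(x-x')/\h}\dd v .
\]
The domain of integration has volume $O(\jb t^{-3})$, and each $v$-derivative of the amplitude costs a factor $\jb t$. Integration by parts gives \eqref{eq:ker}.

Now let $W$ be supported in the ball of center $y$ and radius $r$, with $|W|\le a$ and $|\nabla W|\le a/r$. Let $w(x)=(1+|x-y|/(r+\ell))^{-2}$. By \eqref{eq:ker},
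\[
\|wB_2\|_{\rm HS}+\|B_1w\|_{\rm HS}\le C(1+r/\ell)^{3/2}.
\]
Suppose $x-x'=\ell\xi$ and $W(x)\ne W(x')$. Then one of the two points lies in the ball, and $w^{-1}\le C\jb\xi^2$ at both. Also $|W(x)-W(x')|\le2a\min(1,\ell/r)\jb\xi$. As $\int\jb\xi^6\kappa^2<\infty$, we get
\[
\|[W,B_1]w^{-1}\|_{\rm HS}+\|w^{-1}[W,B_2]\|_{\rm HS}\le Ca\min(1,\ell/r)\,(r/\ell)^{3/2}.
\]
The identity $[W,B_1B_2]=[W,B_1]w^{-1}\,wB_2+B_1w\,w^{-1}[W,B_2]$ yields
\[
\|[W,\Op(\varphi_t)]\|_{\rm tr}\le Ca\big((r/\ell)^2+(r/\ell)^{3/2}\big).
\]
Since $(N\h)^{-1}=(2\pi)^3\h^2$, it follows that
\begin{equation}\label{eq:piece}
[W]_\varphi+\|\nabla W\|_1\le C_\varphi\,a\,(r^2+r^{3/2}).
\end{equation}

A dyadic partition of unity gives $V=\sum_{j\in\mathbb Z}V_j$, where $V_j$ is of the above type with $r_j\sim2^j$ and $a_j=Cr_j^{-1}\jb{r_j}^{-1-\delta}$. The series converges in $L^2$, so the series of commutators converges in Hilbert--Schmidt norm. The bounds \eqref{eq:piece} are summable in $j$, hence $[V]_\varphi<\infty$. To obtain $W_n$, truncate the series and mollify, using \eqref{eq:piece} for the mollification error.
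\end{proof}

For real $W\in L^2$ define
\[
\mathcal C_N(W,\psi)=\frac{i}{N^2\h}\sum_{k}\sum_{j\ne k}\big[W(x_j-x_k),\Op(\psi)_j\big].
\]

\begin{proposition}\label{prop:cook}
For $\varphi\in C_c^\infty(\R^6)$ and all $N$, $t$, $t'$,
\begin{gather}
\|\mathcal C_N(W,\varphi_t)\|\le[W]_\varphi\jb t^{-3/2},\label{eq:cook1}\\
O_N(\varphi;t')-O_N(\varphi;t)=\int_t^{t'}e^{isH_N/\h}\,\mathcal C_N(V,\varphi_s)\,e^{-isH_N/\h}\dd s .\label{eq:cook2}
\end{gather}
Thus the maps $t\mapsto O_N(\varphi;t)$ extend to $[-\infty,\infty]$ and form an equicontinuous family in operator norm.
\end{proposition}

\begin{proof}
Fix $k$ and the value $y$ of $x_k$. The sum over $j\ne k$ acts on antisymmetric functions of the other $N-1$ variables. By \eqref{eq:pauli} its norm is at most $\|[W(\cdot-y),\Op(\varphi_t)]\|_{\rm tr}$. Summing over $k$ gives \eqref{eq:cook1}.

The operator $O_N(\varphi_t)$ preserves the domain of $H_N$, so we may differentiate $O_N(\varphi;t)$ as a form on this domain. The commutator with $H_N^0$ cancels the derivative of $\varphi_t$, and \eqref{eq:cook2} remains.
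\end{proof}

\subsection{A space-time estimate}
We use the following theorem of Serre \cite{Se1,Se2}. Let $\mathbb A$ be a bounded, compactly supported field of nonnegative symmetric $4\times4$ matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
\begin{equation}\label{eq:serre}
\int_{\R^4}(\det\mathbb A)^{1/3}\le C\,\|\Div\mathbb A\|_{\rm meas}^{4/3}.
\end{equation}

\begin{lemma}\label{lem:serre}
Let $(q(s),u(s))\in\R^6$, $s_1\le s\le s_2$, be a random absolutely continuous path with $q'=u$, whose law at each time has a density bounded by one. Let $A$ be an event on which the path is uniformly bounded, and let $\sigma(s,\cdot)$ be the density of the measure $\PP(A\cap\{q(s)\in\cdot\})$. Then, with a universal constant,
\[
\int_{s_1}^{s_2}\!\!\int\sigma^2\dd q\dd s\le C\,\PP(A)^{1/3}I,\qquad
I=\E\Big[1_A\Big(|u(s_1)|+|u(s_2)|+\int_{s_1}^{s_2}|u'|\Big)\Big].
\]
\end{lemma}

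\begin{proof}
We may assume $\PP(A)>0$ and $0<I<\infty$. Let $k=I/\PP(A)$ and $\xi=(k,u)\in\R^4$. Let $G(s,q,u)\le1$ be the density of $\PP(A\cap\{(q(s),u(s))\in\cdot\})$. Define
\[
\mathbb A(ks,q)=k^{-1}1_{[s_1,s_2]}(s)\int\xi\otimes\xi\ G(s,q,u)\dd u .
\]
For $\Psi\in C_c^\infty(\R^4;\R^4)$,
\[
\int\mathbb A:\nabla\Psi=\E\Big[1_A\int_{s_1}^{s_2}\xi(s)\cdot\frac{\mathrm d}{\mathrm ds}\Psi(ks,q(s))\dd s\Big].
\]
Integrating by parts gives $\|\Div\mathbb A\|_{\rm meas}\le2k\PP(A)+I=3I$.

Let $\Sigma(s,q)$ be the covariance matrix of the probability density $G(s,q,\cdot)/\sigma(s,q)$. Then $\det\mathbb A=k^{-2}\sigma^4\det\Sigma$. By Chebyshev's inequality, half of the mass of $G(s,q,\cdot)$ lies in an ellipsoid of volume $C(\det\Sigma)^{1/2}$. Since $G\le1$, this forces $\det\Sigma\ge c\sigma^2$. Now \eqref{eq:serre} gives $k^{1/3}\iint\sigma^2\le CI^{4/3}$, which is the claim.
\end{proof}

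\section{Scattering theory of the Vlasov equation}\label{sec:cl}

We work with a class of solutions wide enough to contain all limits of the quantum dynamics.

\begin{definition}\label{def:weak}
A weak solution of \eqref{eq:V} is a continuous curve $f:\R\to\K$ such that $\int|v|^2f(t)$ is locally integrable in $t$ and
\begin{equation}\label{eq:weak}
\jb{f(t'),\varphi_{t'}}-\jb{f(t),\varphi_t}=\int_t^{t'}b_V(f(s),\varphi_s)\dd s
\end{equation}
for all $\varphi\in C^1_c(\R^6)$ and $t,t'\in\R$. Its profile is $g(t,y,v)=f(t,y+tv,v)$.
\end{definition}

Note that $\jb{f(t),\varphi_t}=\jb{g(t),\varphi}$. By Lemma \ref{lem:disp} ii), the vague limits $g(\pm\infty)\in\K$ always exist. The definition is invariant under $(t,v)\mapsto(-t,-v)$. We write $\rho(t)$ and $F(t)$ for $\rho_{f(t)}$ and $F_{f(t)}$.

\begin{thm}\label{thm:cl}
For every $t_0\in[-\infty,\infty]$ and $h\in\X$ there is exactly one weak solution with $g(t_0)=h$. The profiles $g(t)$, $t\in[-\infty,\infty]$, are supported in a common ball, are equimeasurable with $h$, and depend continuously on $t$ in $L^1(\R^6)$. Moreover,
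\begin{equation}\label{eq:decay}
\|\rho(t)\|_\infty+\|F(t)\|_\infty\le C\jb t^{-3},
\end{equation}
with a constant depending on the solution.
\end{thm}

The rate for $\rho$ is optimal, because $\rho(t)$ has mass one and is supported in a ball of radius $C\jb t$. The theorem allows the following definition.

\begin{definition}
The wave operators are the bijections $\Lambda^\pm:\X\to\X$, $g(0)\mapsto g(\pm\infty)$. The scattering operator is $\mathcal S=\Lambda^+\circ(\Lambda^-)^{-1}$.
\end{definition}

\subsection{Characteristics}
We recall the \emph{superposition principle} in $\R^{\mathbb N}$ \cite[Theorem 7.1]{AT}, which contains the finite-dimensional one. Let $(\nu_t)$ be a weakly continuous curve of probability measures on a compact time interval. Let $c$ be a Borel vector field with $\iint|c^i|\dd\nu_t\dd t<\infty$ for each $i$. Suppose that $\partial_t\nu+\operatorname{div}(c\nu)=0$ against smooth cylindrical functions. Then there is a random path with law $\nu_t$ at each time $t$, whose coordinates are absolutely continuous, and which is an integral curve of $c$.

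Equation \eqref{eq:weak} is the continuity equation for $g$ with vector field $(-tF,F)(t,y+tv)$. By \eqref{eq:Vb} and \eqref{eq:hls} with $\gamma=2$, the quantity $\int\rho|F|$ is locally integrable in time. Testing with cutoffs $\varphi(\cdot/R)$ and letting $R\to\infty$ shows that the mass is constant. It equals one if $g(t_0)\in\X$ for some $t_0\in[-\infty,\infty]$, which we assume from now on.

Apply the superposition principle on consecutive compact intervals and glue the paths. This gives a random path $Z(t)=(Y(t),P(t))$, $t\in\R$, with law $g(t)$, such that
\begin{equation}\label{eq:char}
X=Y+tP,\qquad Y'=-tF(t,X),\qquad P'=F(t,X).
\end{equation}
In particular $X'=P$ and $|Z'|=\jb t|F(t,X)|$. On bounded intervals the length of $Z$ has finite expectation.

For an event $A$, let $\rho_A(t)$ be the density of $\PP(A\cap\{X(t)\in\cdot\})$, and let $F_A=-\nabla V*\rho_A$. Lemma \ref{lem:disp} i) and $\|F_A(t)\|_1\le\|\nabla V\|_1\PP(A)$ give the Lagrangian form of the Cook estimate:
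\begin{equation}\label{eq:cookcl}
\E\big[1_{\{|Z(t)|\le\lambda\}}\jb t\,|F_A(t,X(t))|\big]\le C\lambda^3\jb t^{-2}\,\PP(A).
\end{equation}

\begin{lemma}\label{lem:as}
If the family $(g(t))_{t\ge0}$ is tight, then $\int_0^\infty|Z'|<\infty$ almost surely. The same holds for negative times.
\end{lemma}

\begin{proof}
By \eqref{eq:cookcl}, almost every path has finite length inside each ball. Such a path is either bounded on $[0,\infty)$ or tends to infinity, since otherwise it would cross a fixed shell infinitely often. In the first case its length is finite. The second case has probability at most $\liminf_{t\to\infty}\PP(|Z(t)|>\lambda)$ for every $\lambda$, and hence probability zero.
\end{proof}

The next statement turns an almost sure bound into a uniform one.

\begin{proposition}\label{prop:unif}
Let $J\subset\R$ be an interval, bounded or not, and let $t_1\in J$. Suppose that, almost surely, $|Z(t_1)|\le R$ and
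\[
L:=|Z(t_1)|+\int_J|Z'|\dd t<\infty .
\]
Then $L$ is essentially bounded.
\end{proposition}

\begin{proof}
For an event $A$ put $Q_J(A)^2=\int_J\jb t\int\rho_A^2\dd x\dd t$. We claim that
\begin{equation}\label{eq:Q}
Q_J(A)^2\le C\,\PP(A)^{1/3}\,\E[1_AL].
\end{equation}
By monotone convergence we may assume that $L$ is bounded on $A$, and work on compact subintervals. Lemma \ref{lem:serre} with $(s,q,u)=(t,X,P)$ bounds $\iint\rho_A^2$. On subintervals not containing $0$, apply it again with
\[
s=1/t,\qquad q=X/t=P+sY,\qquad u=Y .
\]
Here $\mathrm dq/\mathrm ds=Y$, the map $(Y,P)\mapsto(q,u)$ preserves volume, and $\sigma(s,q)=|t|^3\rho_A(t,tq)$. Thus $\iint\sigma^2\dd q\dd s=\iint|t|\rho_A^2\dd x\dd t$. In both applications $I\le3\E[1_AL]$, so \eqref{eq:Q} follows.

We need two more bounds. Young's inequality gives, for any events $A$ and $B$,
\begin{equation}\label{eq:young}
\E\Big[1_A\int_J\jb t|F_B(t,X)|\dd t\Big]\le\|\nabla V\|_1\,Q_J(A)\,Q_J(B).
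\end{equation}
Fix $\beta=21/10$. Since $|Z|\le L$ on $J$ and $\beta>2$, Lemma \ref{lem:disp} i) gives
\begin{equation}\label{eq:slow}
\int_J\jb t\|F_B(t)\|_\infty\dd t\le C_1\lambda^\beta\,\PP(B)^{3/10}\qquad\text{if }B\subset\{L\le\lambda\}.
\end{equation}
Write $A_\lambda=\{L>\lambda\}$, $m(\lambda)=\PP(A_\lambda)$ and $Q(\lambda)=Q_J(A_\lambda)$.

\emph{Step 1: $Q$ is bounded.} Let $J'\subset J$ be a compact interval containing $t_1$. The length of $Z$ on $J'$ is integrable, so $Q_{J'}(A_\lambda)<\infty$ by \eqref{eq:Q}. Split $F=F_{A_\lambda^c}+F_{A_\lambda}$. Using \eqref{eq:Q} and \eqref{eq:young} on $J'$, together with \eqref{eq:slow}, we get
\[
Q_{J'}(A_\lambda)^2\le C\,m(\lambda)^{1/3}\big(R+C_1\lambda^\beta+\|\nabla V\|_1Q_{J'}(A_\lambda)^2\big).
\]
Since $L<\infty$ almost surely, we can fix $\lambda$ so large that the last term is absorbed on the left. Letting $J'$ increase to $J$ gives $Q_J(A_\lambda)<\infty$. Also $Q_J(A_\lambda^c)^2\le C\lambda^3\int\jb t^{-2}\dd t$ by Lemma \ref{lem:disp} i). Hence $\int_J\jb t\int\rho^2<\infty$.

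\emph{Step 2: iteration.} For $\lambda\ge4R$ let $\lambda_*=(\lambda/4C_1)^{1/\beta}$. On $A_\lambda$ we have $R+C_1\lambda_*^\beta\le L/2$. By \eqref{eq:slow}, it follows that $L\le2\int_J\jb t|F_{A_{\lambda_*}}(t,X)|\dd t$ on $A_\lambda$. Then \eqref{eq:young} gives
\begin{equation}\label{eq:it}
\lambda\,m(\lambda)\le\E[1_{A_\lambda}L]\le C\,Q(\lambda)\,Q(\lambda_*).
\end{equation}
With \eqref{eq:Q} this yields $Q(\lambda)\le Cm(\lambda)^{1/3}Q(\lambda_*)$. Inserting this bound into \eqref{eq:it}, we find
\begin{equation}\label{eq:rec}
m(\lambda)^{1/3}\le C\lambda^{-1/2}Q(\lambda_*),\qquad Q(\lambda)\le C\lambda^{-1/2}Q(\lambda_*)^2 .
\end{equation}
So $Q(\lambda)=O(\lambda^{-\theta})$ as $\lambda\to\infty$ implies the same bound with $\theta$ replaced by $\frac12+\frac{20}{21}\theta$. Step 1 provides $\theta=0$, and the iterates tend to $21/2$. After finitely many steps $Q(\lambda)=O(\lambda^{-7})$. The first inequality in \eqref{eq:rec} then gives $m(\lambda)=O(\lambda^{-10})$.

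\emph{Step 3: conclusion.} Decompose $F$ according to the events $\{L\le1\}$ and $\{2^j<L\le2^{j+1}\}$, $j\ge0$. By \eqref{eq:slow}, almost surely,
\[
L\le R+\int_J\jb t\|F(t)\|_\infty\dd t\le R+C_1+C\sum_{j\ge0}2^{21j/10}\,2^{-3j}.\qedhere
\]
\end{proof}

For bounded $J$, this is a velocity bound of the type proved for the Coulomb force by Pfaffelmoser \cite{Pf}. To use the proposition with $J=\R$ we need tightness, and this is where repulsion enters.

\begin{lemma}\label{lem:vir}
If $g(t_1)\in\X$ for some $t_1\in\R$, then the energy is conserved and $\sup_{t\in\R}\E|Z(t)|^2<\infty$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:unif}, $Z$ and therefore $\rho$ are bounded on bounded time intervals. Let
\[
U=\frac12\iint V(x-x')\rho(x)\rho(x')\dd x\dd x'\ge0 .
\]
Then $U'=-\E[P\cdot F(t,X)]$. To check this, replace $V$ by an even mollification, differentiate along two independent copies of $X$, and pass to the limit using the boundedness of $\rho$ and $P$. Thus $\frac12\E|P|^2+U$ is constant, which bounds $\E|P|^2$.

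Since $V$ is even, \eqref{A2} gives
\[
\mathcal V:=\E[X\cdot F(t,X)]=-\frac12\iint(x-x')\cdot\nabla V(x-x')\rho(x)\rho(x')\dd x\dd x'\ge0 .
\]
For $t\ge1$ set $K=t^{-2}\E|Y|^2$ and $D=t^2(K/2+U)>0$. From \eqref{eq:char},
\[
D'=t(2U-\mathcal V),\qquad (D/t^2)'=-(K+\mathcal V)/t .
\]
The second identity implies $\int_1^\infty K\dd t/t<\infty$. By \eqref{eq:Vb} and \eqref{eq:hls} with $u(x)=x/t$, we have $U\le CK^{1+\delta/2}$. Hence $\liminf_{t\to\infty}D/t^2=0$.

The first identity gives $D'\le Ct^{-1-\delta}D^{1+\delta/2}$. Therefore, for $t\ge T\ge1$,
\[
D(t)^{-\delta/2}\ge T^{-\delta}\Big(\big(D(T)/T^2\big)^{-\delta/2}-C\Big).
\]
The right side is positive for a suitable $T$. So $D$, and with it $\E|Y|^2$, is bounded as $t\to+\infty$. Negative times follow by time reversal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cl}}
By time reversal we may assume $t_0<+\infty$.

\emph{Decay.} Let $f$ be any weak solution with $g(t_0)=h$, and let $h$ be supported in $\{|z|\le R\}$. We first show that $g(t_1)\in\X$ for some finite $t_1$.

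Only the case $t_0=-\infty$ needs an argument. No mass is lost in the limit $g(t)\to h$, so $(g(t))_{t\le0}$ is tight. By Lemma \ref{lem:as}, $Z(-\infty)$ exists, and its law is $h$. Let $A=\{\sup_{t\le-T}|Z(t)|>R+1\}$. Before time $-T$, each path in $A$ covers a length at least one inside the ball of radius $R+1$. Hence
\[
\PP(A)\le\int_{-\infty}^{-T}\E\Big[1_A1_{\{|Z|\le R+1\}}\jb t\big(|F_{A^c}|+|F_A|\big)(t,X)\Big]\dd t\le\frac{C(R+1)^3}{T}\,\PP(A).
\]
Here we used Lemma \ref{lem:disp} i) with $\beta=3$ for $F_{A^c}$, and \eqref{eq:cookcl} for $F_A$. For large $T$ we get $\PP(A)=0$, and we take $t_1=-T$.

Lemmas \ref{lem:vir} and \ref{lem:as} now show that $Z$ has finite length on $\R$ almost surely. By Proposition \ref{prop:unif} with $J=\R$, all the profiles are supported in a common ball. Lemma \ref{lem:disp} i) gives \eqref{eq:decay}. By \eqref{eq:ll} we also have
\begin{equation}\label{eq:Fll}
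|F(t,x)-F(t,x')|\le C\jb t^{-3}\vartheta(|x-x'|).
\end{equation}

\emph{Uniqueness.} Let $\bar f$ be a second solution with the same datum. Couple the two random paths so that $Z(t_0)=\bar Z(t_0)$. By \eqref{eq:ll}, $\|F-\bar F\|_1\le C\,\E\,\vartheta(|X-\bar X|)$. Combining this with \eqref{eq:decay}, \eqref{eq:Fll} and Jensen's inequality,
\[
e(t):=\E|F(t,X)-\bar F(t,\bar X)|\le C\jb t^{-3}\vartheta\big(\E|X(t)-\bar X(t)|\big).
\]
On the other hand, \eqref{eq:char} gives
\[
X(t)-\bar X(t)=\int_{t_0}^t(t-s)\big(F(s,X)-\bar F(s,\bar X)\big)\dd s .
\]
If $t_0=-\infty$ and $t\le0$, then $d(t)=\int_{-\infty}^t\jb s\,e(s)\dd s$ dominates $\E|X-\bar X|$. So $d'\le C\jb t^{-2}\vartheta(d)$ and $d(-\infty)=0$. Osgood's lemma gives $d=0$, hence $Z=\bar Z$ on $(-\infty,0]$. Starting from a finite time, the same argument applies in both directions on every bounded interval.

\emph{Strong continuity.} By \eqref{eq:Fll}, the divergence-free system \eqref{eq:char} generates volume-preserving homeomorphisms $\Theta_t:Z(0)\mapsto Z(t)$ of $\R^6$. By \eqref{eq:decay} they stay at bounded distance from the identity and converge uniformly as $t\to\pm\infty$. The limits $\Theta_{\pm\infty}$ are therefore continuous and proper, and they push Lebesgue measure forward to itself. Their ranges are closed and of full measure, so they are onto. The Osgood argument above, applied to two characteristics with the same limit, shows that they are injective.

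Thus $g(t)=g(0)\circ\Theta_t^{-1}$ for all $t\in[-\infty,\infty]$, and the profiles are equimeasurable. Weak continuity and constancy of the $L^2$ norm give continuity in $L^2$. The common compact support then gives continuity in $L^1$.

\emph{Existence.} Let $t_0$ be finite, and let $V_n\ge0$ be even mollifications of $V$. The corresponding Vlasov equations have global solutions in $\K$ with profile $h$ at $t_0$ \cite{Do}. Their energies are conserved and bounded in $n$. By Lemma \ref{lem:disp} ii) and the Arzel\`a--Ascoli theorem, a subsequence converges in $\K$ at every time. Since $\nabla V_n\to\nabla V$ in $L^1$, parts ii) and iii) of that lemma show that the limit is a weak solution.

For $t_0=-\infty$, take the solutions with $g_n(-n)=h$. Their energies are bounded in $n$, so a subsequence converges to a weak solution in the same way. Lemma \ref{lem:disp} ii) gives $|\jb{g_n(t)-h,\varphi}|\le C_\varphi/|t|$ for $-n\le t\le-1$. Hence the limit satisfies $g(-\infty)=h$. \qed

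\section{Semiclassical limit for all times}\label{sec:q}

\subsection{Uniform convergence}
We consider states with bounded energy per particle whose classical limit is known at one time, finite or infinite.

\begin{hyp}\label{hyp:st}
The states $\Gamma_N$ satisfy $\Tr\Gamma_NH_N\le CN$. There are $t_0\in[-\infty,\infty]$ and $h\in\X$ such that, for all $\varphi\in C_c^\infty(\R^6)$,
\begin{equation}\tag{A3}\label{A3}
\lim_{N\to\infty}\Tr\Gamma_N\big(O_N(\varphi;t_0)-\jb{h,\varphi}\big)^2=0 .
\end{equation}
\end{hyp}

In a Slater determinant the variance of $O_N(\varphi)$ is $O(1/N)$. For such states and $t_0=0$, \eqref{A3} only says that the normalized one-particle Wigner function converges to $h$ as a distribution.

\begin{thm}\label{thm:q}
Let Assumption \ref{hyp:st} hold, and let $g$ be the profile given by Theorem \ref{thm:cl}. Then, for all $\varphi\in C_c^\infty(\R^6)$,
\[
\lim_{N\to\infty}\ \sup_{t\in[-\infty,\infty]}\Tr\Gamma_N\big(O_N(\varphi;t)-\jb{g(t),\varphi}\big)^2=0 .
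\]
\end{thm}

We derive a Liouville equation for the Wigner measures and solve it by characteristics, a scheme used for bosons by Ammari and Nier \cite{AN}. As in \cite{AFO}, the Cook estimate allows us to pass to the limit under an integral over all times.

\begin{proof}
Choose a sequence $(\varphi^i)$ in $C_c^\infty$ which contains the given $\varphi$, and such that every element of $C^1_c$ is a $C^1$ limit of members supported in a fixed ball.

\emph{Step 1: compactness.} For a finite list $\alpha=(i_1,\dots,i_n)$ let
\[
M_N^\alpha(t)=\Tr\Gamma_N\,O_N(\varphi^{i_1};t)\cdots O_N(\varphi^{i_n};t).
\]
By Proposition \ref{prop:cook}, these functions are bounded and equicontinuous on $[-\infty,\infty]$ for each $\alpha$. Every subsequence thus has a further subsequence along which each $M^\alpha_N$ converges uniformly, to a function $M^\alpha$. We work along such a subsequence.

For finite $t$, \eqref{eq:mom} and the Stone--Weierstrass theorem show that $(\Gamma_N(t))$ has a unique Wigner measure $\mu_t$, and
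\[
M^\alpha(t)=\int_\K\prod_l\jb{f,\varphi_t^{i_l}}\dd\mu_t(f).
\]
Since $V\ge0$ and the energy is conserved, $\Tr\Gamma_N(t)H^0_N\le CN$. Let $\pi_N(t)$ be the empirical measure associated with $\Gamma_N(t)$. Then, uniformly in $N$ and $t$,
\begin{equation}\label{eq:kin}
\E\jb{\pi_N(t),|v|^2}\le C,\qquad\int\jb{f,|v|^2}\dd\mu_t(f)\le C .
\end{equation}

\emph{Step 2: the Liouville equation.} By \eqref{eq:cook2},
\[
\frac{\mathrm d}{\mathrm dt}M^\alpha_N(t)=\sum_l\Tr\Gamma_N(t)\,O_N(\varphi_t^{i_1})\cdots\mathcal C_N(V,\varphi_t^{i_l})\cdots O_N(\varphi_t^{i_n}).
\]
This is bounded by $C_\alpha\jb t^{-3/2}$, uniformly in $N$. To find its limit at a fixed $t$, replace $V$ by one of the approximations $W\in C_c^\infty$ of Lemma \ref{lem:comm}. By \eqref{eq:cook1}, the error can be made arbitrarily small uniformly in $N$. For $\psi\in C_c^\infty$ the symbolic calculus gives, in norm,
\[
\mathcal C_N(W,\psi)=O_N(\Phi)+O(\h),\qquad\Phi(z,z')=-\nabla W(x-x')\cdot\nabla_v\psi(z).
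\]
We can therefore apply \eqref{eq:mom}. The function $\Phi$ is compactly supported in all variables except $v'$, and \eqref{eq:kin} controls a cutoff in $v'$. In the limit the factor $\mathcal C_N(W,\psi)$ thus becomes $\jb{f\otimes f,\Phi}=b_W(f,\psi)$. Lemma \ref{lem:disp} ii) lets us return from $W$ to $V$. Dominated convergence now gives, for $-\infty\le t\le t'\le\infty$,
\begin{equation}\label{eq:liou}
M^\alpha(t')-M^\alpha(t)=\int_t^{t'}\!\!\int_\K\sum_lb_V(f,\varphi_s^{i_l})\prod_{k\ne l}\jb{f,\varphi_s^{i_k}}\dd\mu_s(f)\dd s .
\end{equation}

\emph{Step 3: identification of the limit.} The map $\iota(f)=(\jb{f,\varphi^i})_i$ is a homeomorphism of $\K$ onto a compact subset of $\R^{\mathbb N}$. Let $\nu_t$ be the law of $(\jb{f,\varphi^i_t})_i$ under $\mu_t$. It is supported in $\iota(\K)$, and its moments are the $M^\alpha(t)$. Hence $\nu_t$ extends to a weakly continuous curve on $[-\infty,\infty]$. By \eqref{A3}, $\nu_{t_0}=\delta_{\iota(h)}$.

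Define a Borel vector field on $\iota(\K)$ by
\[
c^i\big(t,(\jb{f,\varphi_t^j})_j\big)=b_V(f,\varphi^i_t),
\]
and extend it by zero. It satisfies $|c^i|\le C_i\jb t^{-2}$. Equation \eqref{eq:liou} is the continuity equation for $(\nu,c)$ tested against monomials. By polynomial approximation in $C^1$ on compact sets, it holds against all smooth cylindrical functions.

Apply the superposition principle in the variable $\arctan t\in[-\pi/2,\pi/2]$. Almost every resulting path stays in the closed set $\iota(\K)$, and so defines a curve of profiles. This curve satisfies \eqref{eq:weak} for every $\varphi^i$, hence for every $\varphi\in C_c^1$. Its kinetic energy is locally integrable by \eqref{eq:kin} and Tonelli's theorem, and its value at $t_0$ is $h$. By the uniqueness in Theorem \ref{thm:cl}, the curve is $g$.

Consequently $M^\alpha(t)=\prod_l\jb{g(t),\varphi^{i_l}}$ on $[-\infty,\infty]$, whatever the subsequence. The uniform convergence of the first and second moments proves the theorem.
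\end{proof}

\subsection{Correlation functions and the scattering operator}
Since $V\in L^2$, the wave operator $\Omega_N^-$, defined as the strong limit of $e^{itH_N/\h}e^{-itH^0_N/\h}$ for $t\to-\infty$, exists. It is an isometry which intertwines $H_N^0$ and $H_N$ \cite[Section XI.5]{RS}.

\begin{corollary}\label{cor:S}
Let $h\in\X$. Let $\Gamma^{\rm in}_N$ be states with $\Tr\Gamma_N^{\rm in}H_N^0\le CN$ and $\Tr\Gamma^{\rm in}_N(O_N(\varphi)-\jb{h,\varphi})^2\to0$ for all $\varphi\in C_c^\infty$. Put $\Gamma_N=\Omega_N^-\Gamma^{\rm in}_N(\Omega_N^-)^*$. Then, for $\varphi^1,\dots,\varphi^n\in C_c^\infty$,
\[
\lim_{N\to\infty}\Tr\Gamma_N\prod_{l=1}^nO_N(\varphi^l;+\infty)=\prod_{l=1}^n\jb{\mathcal Sh,\varphi^l}.
\]
More generally, under Assumption \ref{hyp:st}, $\Tr\Gamma_N\prod_lO_N(\varphi^l;t_l)$ converges to $\prod_l\jb{g(t_l),\varphi^l}$ uniformly in $(t_1,\dots,t_n)\in[-\infty,\infty]^n$.
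\end{corollary}

\begin{proof}
The observables are uniformly bounded. By Theorem \ref{thm:q} and the Cauchy--Schwarz inequality, they can be replaced by their limits one at a time, starting from the right. This proves the general statement. For the first one, note that $O_N(\varphi;-\infty)\Omega_N^-=\Omega_N^-O_N(\varphi)$ and $\Tr\Gamma_NH_N=\Tr\Gamma^{\rm in}_NH_N^0$. Hence Assumption \ref{hyp:st} holds with $t_0=-\infty$.
\end{proof}

\section{Semiclassical properties of Fermi seas}\label{sec:sea}

\subsection{Convergence in trace norm}
We call $h\in\X$ a Fermi sea if it is an indicator function. Such functions arise as limits of ground states of trapped gases \cite{FLS}, so this case describes the release of a cold gas from a trap. Let $\gamma_N(t)$ be the one-particle density matrix of $\Gamma_N(t)$, with $0\le\gamma_N(t)\le1$ and trace $N$. Write $\mathcal U(t)=e^{it\h\Delta/2}$.

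\begin{corollary}\label{cor:tr}
If Assumption \ref{hyp:st} holds and $h$ is a Fermi sea, then
\[
\lim_{N\to\infty}\ \sup_{t\in\R}\ \frac1N\big\|\gamma_N(t)-\mathcal U(t)\,T(g(t))\,\mathcal U(t)^*\big\|_{\rm tr}=0 .
\]
\end{corollary}

\begin{proof}
Let $A=\mathcal U(t)^*\gamma_N(t)\mathcal U(t)$ and $B=T(g(t))$. Both operators lie between $0$ and $1$ and have trace $N$. From $A-B=A(1-B)-(1-A)B$ and the Cauchy--Schwarz inequality,
\[
N^{-1}\|A-B\|_{\rm tr}\le2\big(1-N^{-1}\Tr AB\big)^{1/2}.
\]
By Theorem \ref{thm:cl}, the $g(t)$ are indicator functions and form a compact subset of $L^1$. Given $\eta>0$, choose finitely many $\varphi\in C_c^\infty$ such that each $g(t)$ is within $\eta$ of one of them in $L^1$. Recall that $\|T(\psi)\|_{\rm tr}\le N\|\psi\|_1$. For the appropriate $\varphi$, Theorem \ref{thm:q} gives, uniformly in $t$,
\[
N^{-1}\Tr AB\ge N^{-1}\Tr A\,T(\varphi)-\eta=\jb{g(t),\varphi}-\eta+o(1)\ge1-2\eta+o(1).\qedhere
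\]
\end{proof}

\subsection{The Hartree approximation}
Consider global solutions of the Hartree equation
\[
i\h\,\partial_t\gamma^H_N=\big[-\tfrac{\h^2}2\Delta+V*\rho^H_N,\gamma_N^H\big],\qquad\rho^H_N(x)=N^{-1}\gamma^H_N(x,x),
\]
with $0\le\gamma^H_N\le1$, $\Tr\gamma_N^H=N$ and $\sup_t\Tr|p|^2\gamma^H_N(t)\le CN$. The last bound follows from energy conservation when the initial energy is $O(N)$.

\begin{proposition}
Suppose that $N^{-1}\Tr\gamma_N^H(0)\Op(\varphi)\to\jb{h,\varphi}$ for some $h\in\X$ and all $\varphi\in C_c^\infty$. Let $g$ be the Vlasov profile with $g(0)=h$. Then
\[
N^{-1}\Tr\gamma_N^H(t)\Op(\varphi_t)\longrightarrow\jb{g(t),\varphi}\qquad\text{uniformly in }t\in\R .
\]
If in addition $h$ is a Fermi sea and $(\Gamma_N)$ satisfies Assumption \ref{hyp:st} with this $h$ and $t_0=0$, then
\[
\sup_{t\in\R}N^{-1}\|\gamma_N(t)-\gamma_N^H(t)\|_{\rm tr}\longrightarrow0 .
\]
\end{proposition}

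\begin{proof}
The Husimi functions $f_N(t,z)=\langle z|\gamma^H_N(t)|z\rangle$ lie in $\K$ and have bounded kinetic energy. For fixed $t$ we have $N^{-1}\Tr\gamma^H_N(t)\Op(\varphi_t)=\jb{f_N(t),\varphi_t}+O(\h)$. The time derivative of the left side is
\[
\frac{i}{N\h}\int\rho^H_N(t,y)\,\Tr\gamma^H_N(t)\big[V(\cdot-y),\Op(\varphi_t)\big]\dd y ,
\]
which is bounded by $[V]_\varphi\jb t^{-3/2}$. With $W\in C_c^\infty$ in place of $V$, this expression equals $b_W(f_N(t),\varphi_t)+O(\h)$, by the symbolic calculus in the two-particle state $N^{-2}\gamma_N^H\otimes\gamma_N^H$.

By equicontinuity, Lemma \ref{lem:comm} and Lemma \ref{lem:disp}, every subsequence of $(f_N)$ has a further subsequence converging at all times to a weak solution with datum $h$. Uniqueness, together with equicontinuity on $[-\infty,\infty]$, gives the first claim. The proof of Corollary \ref{cor:tr} then applies to $\gamma^H_N$ as well, and the second claim follows by the triangle inequality.
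\end{proof}

\section{Some open problems}\label{sec:open}

\begin{enumerate}
\item[i)] \emph{Rates.} Theorem \ref{thm:q} is proved by compactness and gives no rate in $N$. Similarly, our proof gives no explicit bound for the constant in \eqref{eq:decay} in terms of the datum.

\item[ii)] \emph{Slowly decaying potentials.} Decay faster than $|x|^{-2}$ is used in Lemma \ref{lem:vir}, and throughout in the form $\nabla V\in L^1$. Our argument does not cover slower decay. In particular, it does not give modified scattering for large solutions of the unscreened Vlasov--Poisson system.

\item[iii)] \emph{Attractive potentials.} Proposition \ref{prop:cook} and Lemma \ref{lem:disp} do not use \eqref{A2}, so asymptotic observables and vague limits $g(\pm\infty)$ exist for either sign of $V$. These limits may have mass less than one. It remains to describe the part of the gas that does not disperse.

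\item[iv)] \emph{Lower dimensions.} In dimension $d$ the classical Cook estimate decays like $\jb t^{1-d}$. This is not integrable for $d\le2$, where some cancellation in the force would have to be used.
\end{enumerate}

\end{document}
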